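\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),font=\upshape}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{^{\mathsf T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Primitive association schemes with small motion lie between two multivariate $P$- and $Q$-polynomial schemes}
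\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The direct powers of a Johnson scheme and their symmetrizations are basic examples of multivariate $P$- and $Q$-polynomial association schemes. A scheme lying between the two is called a Cameron sandwich. Babai's motion conjecture, with these schemes as the exceptions, predicts that a non-identity automorphism of any other primitive association scheme moves a constant proportion of the $n$ vertices. In this paper, we prove the conjecture up to a factor $n^{o(1)}$: such an automorphism moves at least $n\,2^{-C\sqrt{\log n}}$ vertices, where $C$ is an absolute constant. For commutative schemes we obtain the bound $n/(\log n)^C$. For schemes with $d$ classes we obtain $n/d^C$, which settles the bounded-rank form of the conjecture. We recover the underlying set system from the maximal cliques of a graph in the scheme, and we determine it exactly by linear algebra in the Bose--Mesner algebra. No polynomial property is assumed, and the classification of finite simple groups is not used.
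\end{abstract}

\section{Introduction}

A long-term aim of algebraic combinatorics, set out by Bannai--Ito \cite{BI}, is a structure theory of primitive association schemes parallel to that of primitive permutation groups. In this program the $P$- and $Q$-polynomial schemes play the role of symmetric spaces of rank one. Their analogues of higher rank were defined by Bernard--Cramp\'e--Poulain d'Andecy--Vinet--Zaimi \cite{BCPVZ} and Bannai--Kurihara--Zhao--Zhu \cite{BKZZ}. Many families built from subsets and subspaces have since been shown to be multivariate $P$- and $Q$-polynomial, including the interior shells of the Grassmann scheme studied by Zhu \cite{Zhu}. The program also calls for results in the converse direction. Which conditions on an arbitrary primitive scheme force it to come from such a family?

For permutation groups, one answer follows from the classification of finite simple groups. By Cameron \cite{Cameron} and Liebeck--Saxl \cite{LS}, a primitive group that is very large, or has a non-identity element moving fewer than one third of the points, acts on $\ell$-tuples of $k$-subsets of an $m$-set and contains $A_m^\ell$. Babai conjectured a combinatorial analogue; see \cite[Chapter~1]{KivvaThesis}. The \emph{motion} of a scheme is the least number of vertices moved by a non-identity automorphism. The conjecture asserts that a primitive scheme on $n$ vertices has motion at least $\gamma n$, for an absolute constant $\gamma>0$, unless it comes from one of these groups. In its bounded-rank form, $\gamma$ may depend on the number $d$ of classes. Examples of Eberhard \cite{Eberhard} show that the list of exceptions has to be enlarged. Following his proposal, we take as exceptions all schemes lying between a direct power of a Johnson scheme and its symmetrization. Both ends of such a \emph{Cameron sandwich} are multivariate $P$- and $Q$-polynomial.

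Babai \cite{Babai81} proved the lower bound $(\sqrt n-1)/2$ for the motion of a primitive scheme with $d\geq2$. Sun--Wilmes \cite{SW} later classified the primitive schemes with more than $\exp(n^{1/3}(\log n)^{O(1)})$ automorphisms. Linear bounds were obtained by Babai \cite{Babai14} for strongly regular graphs, and by Kivva for $d=3$ \cite{Kivva4} and for $P$-polynomial schemes with $d$ fixed \cite{KivvaDRG}. Pyber--Skresanov \cite{PS} proved a bound of order $n/(\log n)^6$ for $P$-polynomial schemes. To our knowledge, the bounded-rank form was open for every $d\geq4$, and no bound of the form $n^{1-o(1)}$ was known for general primitive schemes, even symmetric ones.

In this paper, we show that a primitive scheme which is not a Cameron sandwich has motion at least
\[
 \max\bigl\{n\,2^{-C\sqrt{\log n}},\ n/d^{C}\bigr\},
\]
and at least $n/(\log n)^C$ if it is commutative. The method is suggested by the Grassmann shells. There, one of the three generating spherical functions in \cite{Zhu} is an affine function of the number of projective points shared by two subspaces. We show that a single automorphism with small support forces a set of ``points'' of this kind to exist, and then we prove that the resulting set system is a complete product.

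Several ingredients come from earlier work. The use of distinguishing sets and of an eigenvalue bound for the support of an automorphism is due to Babai \cite{Babai81,Babai14}. Large cliques are central in \cite{SW,Kivva4}; there they meet in at most one vertex, whereas ours may have large intersections. Averaging over geodesics appears in \cite{PS}, and our diameter bound for commutative schemes adapts an argument of Petridis \cite{Petridis}. We prove everything we need from these sources.

The sections are arranged as follows. Section~\ref{sec:def} gives the definitions and states the main theorem. Section~\ref{sec:cliques} constructs set systems from maximal cliques. In Sections~\ref{sec:product} and~\ref{sec:sandwich}, we prove a version of the main theorem in terms of a diameter. In Section~\ref{sec:diam}, we bound this diameter and deduce the main theorem.

\section{Cameron sandwiches and motion}\label{sec:def}

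In this section, we fix notation, state the main theorem and record two counting lemmas. Logarithms are to base $2$.

Let $\X=(X,\{R_i\}_{i=0}^d)$ be an association scheme on $n\geq2$ vertices, with diagonal relation $R_0$. We do not assume commutativity, so $\X$ is a homogeneous coherent configuration of rank $d+1$. Write $r(x,y)=i$ if $(x,y)\in R_i$. For a relation $R$, put $R(x)=\{y\mid(x,y)\in R\}$. Let $n_i=|R_i(x)|$, let $A_i$ be the adjacency matrix of $R_i$, and let $\A$ be the real algebra spanned by the $A_i$. We identify a relation with its adjacency matrix when convenient.

A function or relation on $X\times X$ is \emph{coherent} if it depends only on $r(x,y)$, that is, if it belongs to $\A$. The number of $z$ for which $(r(x,z),r(z,y))$ lies in a prescribed set is a coherent function of $(x,y)$. So is the distance in a connected coherent graph, which therefore has diameter at most $d$. Let $\Gamma_i$ be the graph $R_i\cup R_i\tr$. The scheme is \emph{primitive} if $\Gamma_1,\ldots,\Gamma_d$ are connected. An \emph{automorphism} is a permutation of $X$ preserving every $R_i$.

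\begin{definition}[{cf.\ \cite{Eberhard}}]
Let $k,\ell\geq1$ and $m\geq2k$. For $\ell$-tuples $x,y$ of $k$-subsets of an $m$-set, put
\[
 s(x,y)=(k-|x_1\cap y_1|,\ldots,k-|x_\ell\cap y_\ell|).
\]
The direct power $J(m,k)^{\otimes\ell}$ classifies pairs by the vector $s(x,y)$. Its symmetrization $\mathcal C(m,k,\ell)$ classifies them by the multiset of entries of $s(x,y)$. A scheme is a \emph{Cameron sandwich} if, after relabelling its vertices, each of its relations is a union of relations of $J(m,k)^{\otimes\ell}$ and is contained in a relation of $\mathcal C(m,k,\ell)$.
\end{definition}

\begin{remark}
The scheme $J(m,k)^{\otimes\ell}$ is $\ell$-variate $P$- and $Q$-polynomial on the box $\{0,\ldots,k\}^\ell$, and $\mathcal C(m,k,\ell)$ is $k$-variate $P$- and $Q$-polynomial on the simplex $\{\alpha\in\mathbb N^k\mid|\alpha|\leq\ell\}$; see \cite{BKZZ}. The Johnson schemes, the Hamming schemes and the one-class schemes are Cameron sandwiches. A transposition in one coordinate is an automorphism of every Cameron sandwich, and it moves at most $2kn/m$ vertices.
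\end{remark}

The following is the main theorem of the paper.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\X$ be a primitive association scheme with $n$ vertices and $d$ classes which is not a Cameron sandwich. If a non-identity automorphism of $\X$ moves exactly $\mu n$ vertices, then
\begin{enumerate}
 \item $\mu\geq2^{-C\sqrt{\log n}}$;
 \item $\mu\geq d^{-C}$;
 \item $\mu\geq(\log n)^{-C}$ if $\X$ is commutative.
\end{enumerate}
\end{theorem}

We call $\Gamma_j$ a \emph{displacement graph} of an automorphism $g$ if $j=r(x,gx)$ for some $x$ with $gx\neq x$.

\begin{lemma}\label{lem:dist}
Suppose that $g$ moves $\mu n$ vertices and that $x,x'$ are adjacent in a displacement graph of $g$. Then $r(z,x)\neq r(z,x')$ for at most $\mu n$ vertices $z$.
\end{lemma}
\begin{proof}
The number of such $z$ is a symmetric coherent function of $(x,x')$, so we may assume $x'=gx$. Then every such $z$ is moved by $g$.
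\end{proof}

\begin{lemma}\label{lem:geo}
Let $\Gamma$ be a connected coherent graph of diameter at most $D$, and let $Y\subseteq X$. Then all but at most $(D+1)|Y|n$ ordered pairs of vertices are joined by a path of $\Gamma$ avoiding $Y$.
\end{lemma}
\begin{proof}
All pairs in $R_i$ have the same distance $t$ and are joined by the same number of geodesics. Choose a pair in $R_i$ and one of its geodesics uniformly at random. The number of choices having $z$ in position $u$ is the diagonal entry $(\Gamma^uA_i\Gamma^{t-u})(z,z)$, which is independent of $z$. Hence each vertex of the geodesic is uniformly distributed, and the geodesic meets $Y$ with probability at most $(D+1)|Y|/n$. Sum over $i$.
\end{proof}

\section{Set systems arising from maximal cliques}\label{sec:cliques}

In this section, we show that a coherent graph with many triangles, in which non-adjacent vertices have few common neighbours, gives a set system with coherent intersection sizes. Primitivity is not needed here.

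Let $S$ be a symmetric, reflexive, coherent relation, and put $N=|S(x)|$ and $\psi(x,y)=|S(x)\cap S(y)|$. A \emph{clique} is a set $Q$ with $Q\times Q\subseteq S$. Let $\nu$ be the largest size of a clique.

\begin{theorem}\label{thm:cliques}
Let $0<\beta\leq1$ and $0<\zeta\leq\beta^3/300$. Assume that $\psi(x,y)\leq\zeta^4N$ whenever $(x,y)\notin S$, and that for each $x$ at least $\beta N$ vertices $u\in S(x)$ satisfy $\psi(x,u)\geq\beta N$. Then $\nu\geq\beta N/2$, and there is an $\Aut(\X)$-invariant family $\Q$ of maximal cliques with the following properties.
\begin{enumerate}
 \item Every $Q\in\Q$ satisfies $\nu-9\zeta N/\beta\leq|Q|\leq\nu$.
 \item If $Q\in\Q$ and $x\notin Q$, then $|S(x)\cap Q|\leq\zeta^4N$. Distinct members of $\Q$ share at most $\zeta^4N$ vertices.
 \item For $B_x=\{Q\in\Q\mid x\in Q\}$, the function $|B_x\cap B_y|$ is coherent. The constant $K=|B_x|$ satisfies $1\leq K\leq4/\beta$.
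\end{enumerate}
\end{theorem}

We first show how cliques arise.

\begin{lemma}\label{lem:typical}
Under the assumptions of Theorem~\ref{thm:cliques}, fix $x\in X$. All but at most $\zeta^2N$ vertices $u\in S(x)$ have the following property: if $\psi(x,u)>3\zeta N$, then $x$ and $u$ lie in a maximal clique of size at least $\psi(x,u)-\zeta N$.
\end{lemma}
\begin{proof}
There are at most $N^2\cdot\zeta^4N$ triples $(u,y,z)\in S(x)^3$ with $(y,z)\notin S$ and $u\in S(y)\cap S(z)$. So, for all but at most $\zeta^2N$ choices of $u$, the set $U=S(x)\cap S(u)$ contains at most $\zeta^2N^2$ ordered pairs outside $S$. For such a $u$, delete from $U$ every $y$ with $|U\setminus S(y)|>\zeta N$. This deletes at most $\zeta N$ vertices, and it keeps $x$ and $u$. If $|U|>3\zeta N$, any two remaining vertices $y,z$ satisfy $\psi(y,z)>\zeta N\geq\zeta^4N$. They therefore form a clique, which we extend to a maximal one.
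\end{proof}

We call the vertices with this property \emph{typical} for $x$.

\begin{proof}[Proof of Theorem~\ref{thm:cliques}]
Let $Q$ be any maximal clique and let $x\notin Q$. Some $y\in Q$ lies outside $S(x)$, and $S(x)\cap Q\subseteq S(x)\cap S(y)$. If $Q'\neq Q$ is another maximal clique, we may take $x\in Q'\setminus Q$. Thus (ii) holds for all maximal cliques.

Call a maximal clique \emph{big} if its size is at least $\beta N/2$, and put $L=\lceil4/\beta\rceil$. If $L$ big cliques contained $x$, their union would be a subset of $S(x)$ of size at least $2N-L^2\zeta^4N>N$. So each vertex lies in at most $L-1\leq4/\beta$ big cliques.

Since $\beta>\zeta^2$, Lemma~\ref{lem:typical} gives $\nu\geq(\beta-\zeta)N$, and hence $\nu-2L\zeta N\geq\beta N/2$. Fix a vertex $x_0$ in a clique of size $\nu$. Among the $L$ intervals $[T-2\zeta N,T)$ with $T=\nu-2i\zeta N$ and $0\leq i<L$, choose one that contains the size of no maximal clique through $x_0$. Let $\Q$ consist of all maximal cliques of size at least $T-\zeta N$. These cliques are big, they satisfy (i), and $B_{x_0}\neq\varnothing$. The family is invariant under $\Aut(\X)$.

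Define a coherent relation by $Y(x)=\{u\in S(x)\mid\psi(x,u)\geq T-\zeta N\}$. Every member of $B_x$ is contained in $Y(x)$. If $u\in Y(x_0)$ is typical for $x_0$, then $x_0$ and $u$ lie in a maximal clique of size at least $T-2\zeta N$. By the choice of $T$, its size is at least $T$, so $\psi(x_0,u)\geq T$. Hence at most $\zeta^2N$ vertices $u\in Y(x_0)$ have $\psi(x_0,u)<T$. By coherence, the same holds with any $x$ in place of $x_0$. A vertex $u\in Y(x)$ which is typical for $x$ and has $\psi(x,u)\geq T$ lies in a member of $B_x$. Therefore the members of $B_x$ cover all but at most $2\zeta^2N$ vertices of $Y(x)$.

Combining this with (i), (ii) and $|B_x|,|B_y|\leq4/\beta$, we obtain
\[
 \Bigl|\,|Y(x)\cap Y(y)|-|B_x\cap B_y|\,\nu\,\Bigr|
 \leq\Bigl(\frac{36\zeta}{\beta^2}+\frac{16\zeta^4}{\beta^2}+4\zeta^2\Bigr)N
 <\frac{\beta N}{4}\leq\frac\nu2 .
\]
Thus $|B_x\cap B_y|$ is the integer nearest to the coherent function $|Y(x)\cap Y(y)|/\nu$. This proves (iii).
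\end{proof}

\begin{remark}
In the notation of \cite{Zhu}, the vertices of the shell $X_i$ of $\operatorname{Gr}_q(a+b,a)$ are triples $(U,W,T)$, where $W$ is an $i$-dimensional subspace of $\mathbb F_q^b$. Fix $q,a,i$, let $b$ be large, and let $S$ be the relation $W\cap W'\neq0$. Then Theorem~\ref{thm:cliques} applies, and the members of $\Q$ are the sets $\{(U,W,T)\mid L\subseteq W\}$ for the one-dimensional subspaces $L$ of $\mathbb F_q^b$. So $B_x$ is the set of projective points of $W$.
\end{remark}

\section{The product structure}\label{sec:product}

This section and the next are devoted to the following theorem. Here we identify the vertex set, and in Section~\ref{sec:sandwich} we identify the relations.

\begin{theorem}\label{thm:diam}
There is an absolute constant $C_0$ with the following property. Let $g$ be a non-identity automorphism of a primitive scheme $\X$, moving $\mu n$ vertices. Suppose that $D\geq2$ and that all displacement graphs of $g$ have diameter at most $D$. If $\mu\leq D^{-C_0}$, then $\X$ is a Cameron sandwich.
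\end{theorem}

We keep these assumptions until the end of Section~\ref{sec:sandwich}. We write $u\preceq v$ if $u\leq D^cv$, and we let $\eps$ denote a real number with $|\eps|\leq D^c\mu^{c'}$. Here $c,c'$ are positive absolute constants, independent of $C_0$, which may change at each occurrence. Only finitely many such estimates are made. By taking $C_0$ large, we may therefore assume that each $\eps$ is smaller in absolute value than any fixed negative power of $D$ that we need.

\subsection{Construction of the points}

\begin{lemma}\label{lem:dominant}
Some symmetric relation $R_\infty$ of $\X$ has valency $n-N$ with $N\leq D\mu n$. Let $S$ be its complement, and put $\eta=N/(n-N)$ and $\beta=1/(8D^2)$. Then the following hold.
\begin{enumerate}
 \item If $(x,y)\notin S$, then $\psi(x,y)\leq\eta N$.
 \item Every nonzero orthogonal projection $E\in\A$ with $E\one=0$ has rank at least $n/(2N)$.
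 \item For each $x$, at least $\beta N$ vertices $u\in S(x)$ satisfy $\psi(x,u)\geq\beta N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dist} along a path. For all $x,y$, we get $r(z,x)\neq r(z,y)$ for at most $D\mu n$ vertices $z$. Averaging over $x,y$ gives $\sum_i(n_i/n)^2\geq1-D\mu$. So some $n_i$ is at least $(1-D\mu)n>n/2$, and the corresponding relation $R_\infty$ is symmetric and different from $R_0$. Since $\sum_y\psi(x,y)=N^2$ and $\psi$ is constant on $R_\infty$, (i) follows.

Let $E$ be as in (ii), and put $\phi=nE/\rank E$. Then $\phi$ is the Gram matrix of a system of unit vectors, and its row sums are zero. Its value on $R_\infty$ is therefore
\begin{equation}\label{eq:phi}
 \phi_\infty=-\frac1{n-N}\sum_{y\in S(x)}\phi(x,y),
\end{equation}
so that $|\phi_\infty|\leq\eta$. Hence $n/\rank E=\sum_y\phi(x,y)^2\leq N+(n-N)\eta^2\leq2N$, which is (ii).

Let $\Omega$ be the set of vertices moved by $g$. The symmetric coherent function $|S(x)\setminus S(y)|$ satisfies the triangle inequality and is at least $(1-\eta)N$ on $R_\infty$. So $|S(x)\setminus S(gx)|\geq(1-\eta)N/D$ for every $x\in\Omega$. Moreover, $S(x)\setminus S(gx)\subseteq\Omega$. If $\theta$ is the largest eigenvalue of $S$ on $\one^\perp$, we obtain
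\[
 |\Omega|(1-\eta)N/D\leq\one_\Omega\tr S\one_\Omega\leq|\Omega|\bigl(\mu N+(1-\mu)\theta\bigr),
\]
and hence $\theta\geq N/(2D)$. Now let $E\in\A$ be the projection onto the $\theta$-eigenspace within $\one^\perp$. Then $\sum_{y\in S(x)}\phi(x,y)=\theta$, and $\phi_\infty<0$ by \eqref{eq:phi}. The Cauchy--Schwarz inequality gives
\[
 \frac{N^2}{4D^2}\leq\theta^2\leq\sum_{u,y\in S(x)}\phi(u,y)\leq\sum_{u\in S(x)}\psi(x,u).
\]
Thus the average of $\psi(x,u)$ over $u\in S(x)$ is at least $2\beta N$. Since $\psi\leq N$, (iii) follows.
\end{proof}

Apply Theorem~\ref{thm:cliques} with $\zeta=\eta^{1/4}$. We call the members of $\Q$ \emph{points} and denote them by $a,b,e,\ldots$. We write $Q_a$ for the point $a$ regarded as a set of vertices. The equivalence relation $B_x=B_y$ is coherent, and it is not universal because $|Q_a|<n$. By primitivity, it is trivial. \emph{From now on we identify each vertex $x$ with the set $B_x$ of $K$ points.} Then $|x\cap y|$ is coherent, and $g$ acts on the vertices through a permutation of the points.

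Put $\lambda=n/\nu$. We have
\begin{gather}
 K\preceq1,\qquad N\preceq\nu,\qquad 1/\lambda=\eps,\qquad|\Q|\preceq\lambda,\qquad|Q_a|=(1+\eps)\nu,\notag\\
 |S(x)\cap Q_a|\preceq\nu/\lambda\quad(a\notin x),\qquad
 |Q_a\cap Q_b|\preceq\nu/\lambda\quad(a\neq b),\label{eq:codeg}
\end{gather}
since $\eta N\leq2N^2/n\preceq\nu/\lambda$. The last estimate shows that, for any set $T$ of at most $\eps\lambda$ points and any point $a$,
\begin{equation}\label{eq:avoid}
 x\cap T\subseteq\{a\}\quad\text{for all but at most $\eps\nu$ vertices $x\in Q_a$.}
\end{equation}

If $ga\neq a$, then $g$ moves every vertex of $Q_a\setminus Q_{ga}$, and there are at least $\nu/2$ of these. Hence $g$ moves at most $2K\mu\lambda=\eps\lambda$ points. Call a vertex \emph{plain} if exactly one of its points is moved. Fix a moved point $p$. By \eqref{eq:avoid}, all but at most $\eps\nu$ vertices of $Q_p$ are plain.

For $a\in x$ and $b\notin x$, write $x-a+b$ for $(x\setminus\{a\})\cup\{b\}$. Let $\Lambda$ be the coherent graph defined by $|x\cap x'|=K-1$. In what follows, the words \emph{adjacent} and \emph{neighbour} refer to $\Lambda$. If $x$ is plain with moved point $a$, then $g^{\pm1}x=x-a+g^{\pm1}a$ is a neighbour of $x$. Let $\Lambda'\subseteq\Lambda$ be the union of the displacement graphs $\Gamma_{r(x,gx)}$ over all plain $x$. Both $\Lambda'$ and $\Lambda$ are connected, of diameter at most $D$.

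Join two points $a,b$ if $x$ and $x-a+b$ are both vertices for some $x$. We call the components of the resulting graph on $\Q$ the \emph{parts}. An adjacent pair $(x,x-a+b)$ has \emph{type} $P$ if $a,b$ lie in the part $P$. Since $\Lambda$ is connected, $|x\cap P|$ is a constant $\kappa_P\geq1$. Double counting gives $|P|=(1+\eps)\kappa_P\lambda$. Note also that
\begin{equation}\label{eq:types}
 \text{every relation $R_j\subseteq\Lambda$ contains pairs of every type.}
\end{equation}
Indeed, if the type $P$ were missing, the connectedness of $\Gamma_j$ would make the nonempty set $x\cap P$ independent of $x$, contradicting $|Q_a|<n$.

\subsection{From approximate to exact regularity}

Let $Z$ be the $X\times\Q$ incidence matrix, so that $(Zh)(x)=\sum_{a\in x}h(a)$ and $ZZ\tr\in\A$. Every function in $\ker Z$ is constant on each part. The next lemma is the source of the exact statements below.

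\begin{lemma}\label{lem:rigid}
Let $h:\Q\to\R$ and $\gamma\in\R$. Suppose that $Zh=\gamma$ outside a set $Y$ of at most $2N$ vertices. Then there is a function $h_0$, constant on each part, such that $Zh_0=\gamma$ everywhere and $h(a)=h_0(a)$ for every $a$ with $|Q_a\cap Y|\leq\nu/2$.
\end{lemma}
\begin{proof}
We first show that every nonzero eigenvalue of $Z\tr Z$ is at least $\nu/2$. The diagonal entries of this matrix are at least $3\nu/4$. By \eqref{eq:codeg}, its off-diagonal part has Frobenius norm $\preceq\nu$, so the number of eigenvalues of that part below $-\nu/4$ is $\preceq1$. By Weyl's inequality, the number of eigenvalues of $Z\tr Z$ below $\nu/2$, counted with multiplicity, is $\preceq1$. A nonzero one would be an eigenvalue of $ZZ\tr$ with the same multiplicity, and it would differ from the row sum of $ZZ\tr$. By Lemma~\ref{lem:dominant}(ii), its multiplicity would be at least $1/(2D\mu)$, a contradiction. Hence
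\begin{equation}\label{eq:gap}
 \|Zf\|^2\geq\frac\nu2\dist(f,\ker Z)^2\qquad(f:\Q\to\R).
\end{equation}

If $x$ and $x-a+b$ are vertices outside $Y$, then $h(a)=h(b)$. So the multiset $\{h(a)\mid a\in x\}$ is constant along paths of $\Lambda$ avoiding $Y$. By Lemma~\ref{lem:geo}, it equals a fixed multiset $H$ for all but at most $\eps n$ vertices $x$. In particular, at most $\eps\lambda$ points have a value outside $H$.

Let $\alpha$ occur $u\geq1$ times in $H$, and put $L=h^{-1}(\alpha)$. The function $Z(\one_L-u/K)$ is bounded by $K$ in absolute value and vanishes outside at most $\eps n$ vertices. By \eqref{eq:gap}, $\one_L$ has squared distance at most $\eps\lambda$ from a function that is constant on each part. Hence $\min\{|P\cap L|,|P\setminus L|\}\leq\eps\lambda$ for each part $P$. There are at most $K$ values $\alpha$ and at most $K$ parts. It follows that $h$ agrees with a function $h_0$, constant on each part, outside a set $T$ of at most $\eps\lambda$ points.

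Some vertex outside $Y$ is disjoint from $T$, so the constant $Zh_0$ equals $\gamma$. If $|Q_a\cap Y|\leq\nu/2$, then \eqref{eq:avoid} provides $x\in Q_a\setminus Y$ with $x\cap T\subseteq\{a\}$. Comparing $(Zh)(x)$ with $(Zh_0)(x)$ gives $h(a)=h_0(a)$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $M\in\A$, and let $b,b'$ be distinct points of the same part.
\begin{enumerate}
 \item If $b,b'\notin x$, then $(MZ)(x,b)=(MZ)(x,b')$.
 \item Outside $\{b,b'\}$, the function $a\mapsto(Z\tr MZ)(a,b)-(Z\tr MZ)(a,b')$ agrees with a function $h_0\in\ker Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), put $h(a)=(MZ)(x,a)$. Then $(Zh)(y)=(MZZ\tr)(x,y)$ is constant for $y\notin S(x)$. Apply Lemma~\ref{lem:rigid} with $Y=S(x)$, using \eqref{eq:codeg}. For (ii), let $h$ be the given function. By (i) applied to $ZZ\tr M$, the function $Zh$ vanishes outside $Y=Q_b\cup Q_{b'}$. Apply Lemma~\ref{lem:rigid} and \eqref{eq:codeg} again.
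\end{proof}

\begin{lemma}\label{lem:exchange}
Let $M\in\A$ be symmetric and supported on adjacent pairs. For distinct points $a,b$, let $t^M(a,b)$ be the sum of $M(x,x')$ over all pairs of vertices with $x'=x-a+b$. Then $t^M$ takes a constant value $t^M_P$ on the pairs of distinct points of each part $P$, and $|P|\,t^M_P$ is independent of $P$.
\end{lemma}
\begin{proof}
Let $\Delta\in\A$ be the Laplacian of $M$, that is, its row sum times $I$, minus $M$. Then $Z\tr\Delta Z$ is the Laplacian of the symmetric weight $t^M$, which vanishes between different parts. Apply Lemma~\ref{lem:uniform}(ii) to $\Delta$ and to $b,b'\in P$. The function $h_0$ vanishes on all other parts. As $Zh_0=0$, it also vanishes on $P$. Thus $t^M(a,b)=t^M(a,b')$ for $a\neq b,b'$, which gives the first assertion.

For a pair $(x,x')=(x,x-a+b)$ of type $P$, we have
\[
 (\one_x-\one_{x'})\tr ZZ\tr\Delta ZZ\tr(\one_x-\one_{x'})
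 =(\one_a-\one_b)\tr Z\tr\Delta Z(\one_a-\one_b)=2|P|\,t^M_P,
\]
where $\one_x$ and $\one_a$ are standard basis vectors. The left-hand side depends only on $r(x,x')$. The second assertion follows from \eqref{eq:types}.
\end{proof}

Let $P_0$ be the part containing $p$. Each plain vertex of $Q_p$ contributes to $t^{\Lambda'}(p,gp)$, and $t^{\Lambda'}\leq t^\Lambda\leq\nu$. Therefore
\begin{equation}\label{eq:t}
 t^{\Lambda'}_{P_0}=(1+\eps)\nu,\qquad t^{\Lambda}_{P_0}=(1+\eps)\nu.
\end{equation}
To transfer these estimates to the other parts, we need the following lemma.

\begin{lemma}\label{lem:kappa}
All the numbers $\kappa_P$ are equal.
\end{lemma}
\begin{proof}
We first estimate $|Q_a\cap Q_b|$. For distinct $b,b'\in P$, put $h(a)=|Q_a\cap Q_b|-|Q_a\cap Q_{b'}|$. The sum of $h$ over a part $P'$ is $\kappa_{P'}(|Q_b|-|Q_{b'}|)=\eps\nu$. Also $h(b)+h(b')=|Q_b|-|Q_{b'}|=\eps\nu$. By Lemma~\ref{lem:uniform}(ii) with $M=I$, the function $h$ is constant on $P'\setminus\{b,b'\}$, so its value there is $\eps\nu/\lambda$. Fix $a$, and put $\delta=1$ if $a\in P$ and $\delta=0$ otherwise. Since $\sum_{b\in P\setminus\{a\}}|Q_a\cap Q_b|=(\kappa_P-\delta)|Q_a|$, we obtain
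\begin{equation}\label{eq:pair}
 |Q_a\cap Q_b|=\Bigl(1-\frac{\delta}{\kappa_P}+\eps\Bigr)\frac\nu\lambda\qquad(b\in P\setminus\{a\}).
\end{equation}

For adjacent $x,x'$, let $F(x,x')$ be the number of vertices $y$ with $|y\cap x|=1$ and $|y\cap x'|=2$. Put $F=0$ on all other pairs. Then $F\in\A$. The average of $F$ over the ordered pairs of type $P$ is $t_P^{F+F\tr}/(2t_P^\Lambda)$. By Lemma~\ref{lem:exchange}, it is independent of $P$.

We now compute this average. If $x'=x-a+b$, then $F(x,x')$ counts the vertices $y$ with $b\in y$, $a\notin y$ and $|y\cap x|=1$. Hence
\begin{equation}\label{eq:F}
 0\leq\sum_{e\in x\setminus\{a\}}|Q_e\cap Q_b|-F(x,x')\leq K\,u(x,b),
\end{equation}
where $u(x,b)$ is the number of $y\in Q_b$ with $|y\cap x|\geq2$. By \eqref{eq:codeg}, we have $\sum_bu(x,b)\preceq\nu/\lambda$. So the sum of the right-hand side of \eqref{eq:F} over all adjacent pairs is $\preceq n\nu/\lambda$. By Lemma~\ref{lem:exchange} and \eqref{eq:t}, the number of ordered pairs of type $P$ is
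\[
 |P|(|P|-1)t_P^\Lambda=(|P|-1)|P_0|t^\Lambda_{P_0}\geq n\lambda/4 .
\]
Thus the average of the difference in \eqref{eq:F} is $\preceq\nu/\lambda^2$. The set $x\setminus\{a\}$ has $K-1$ points, of which $\kappa_P-1$ lie in $P$. By \eqref{eq:pair}, the average of $F$ is therefore
\[
 \Bigl(K-2+\frac1{\kappa_P}+\eps\Bigr)\frac\nu\lambda .
\]
So the numbers $1/\kappa_P$ differ by at most $\eps$. Since the $\kappa_P$ are integers bounded by $K\preceq1$, they are equal.
\end{proof}

Let $k$ be the common value of the $\kappa_P$, and let $\ell=K/k$ be the number of parts.

\begin{lemma}\label{lem:product}
All parts have the same size $m=(1+\eps)k\lambda$, and $X$ consists of all sets that meet each part in exactly $k$ points. Each vertex has at most $\eps m$ neighbours that are not joined to it in $\Lambda'$.
\end{lemma}
\begin{proof}
Every part has size $(1+\eps)k\lambda$. By Lemma~\ref{lem:exchange} and \eqref{eq:t}, we get $t_P^{\Lambda'}=(1+\eps)\nu$ for every $P$. Hence the valency of $\Lambda'$ is
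\begin{equation}\label{eq:val}
 \frac1n\sum_P|P|(|P|-1)t_P^{\Lambda'}=(1+\eps)Kk\lambda .
\end{equation}
Fix $x$. For $b\in P\setminus x$, the entry $(\Lambda Z)(x,b)$ is the number of $a\in x\cap P$ with $x-a+b\in X$. By Lemma~\ref{lem:uniform}(i), it is an integer $w_P\leq k$ independent of $b$. So the valency of $\Lambda$ is
\[
 \sum_Pw_P(|P|-k)=(1+\eps)k\lambda\sum_Pw_P .
\]
This is at least \eqref{eq:val}. The integer $\sum_Pw_P\leq K$ must therefore equal $K$, and $w_P=k$ for all $P$. Thus $X$ is closed under replacing a point of a vertex by any new point of the same part. This gives the description of $X$.

A pair of type $P$ now has exactly $|P|-2$ common neighbours. By \eqref{eq:types}, all parts have the same size. The last assertion follows by comparing the two valencies.
\end{proof}

\section{The sandwich structure}\label{sec:sandwich}

In this section, we determine the relations of $\X$ and complete the proof of Theorem~\ref{thm:diam}. We first show that exchanging a point outside $x\cap y$ rarely changes $r(x,y)$.

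\begin{lemma}\label{lem:twin}
For any vertices $x,y$, at most $\eps m$ neighbours $x'$ of $x$ satisfy both $|x'\cap y|=|x\cap y|$ and $r(x',y)\neq r(x,y)$.
\end{lemma}
\begin{proof}
Call a triple $(x,x',y)$ with these two properties \emph{bad}. Fix $i$. We claim that, for each $(x,x')\in\Lambda'$, at most $\eps n_i$ vertices $y\in R_i(x)$ give a bad triple. This number is coherent in $(x,x')$, and $g$ permutes the plain vertices. So we may assume that $x$ is plain and $x'=g^{\pm1}x=x-a+b$. Here $a$ is the only moved point of $x$, and $b$ is moved.

By Lemma~\ref{lem:uniform}(i) with $M=A_i$, each point outside $x$ lies in at most $kn_i/(m-k)$ members of $R_i(x)$. There are at most $\eps\lambda$ moved points. Hence all but at most $\eps n_i$ vertices $y\in R_i(x)$ have no moved point outside $x$. Such a $y$ does not contain $b$. If $|x'\cap y|=|x\cap y|$, it does not contain $a$ either. Then $gy=y$, and so $r(x',y)=r(x,y)$. This proves the claim.

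Now count the bad triples with $(x,x')\in\Lambda'$ and $(x,y)\in R_i$ in two ways. By coherence, each $(x,y)\in R_i$ lies in the same number of them. By the claim, this number is at most $\eps$ times the valency of $\Lambda'$, hence at most $\eps m$. The neighbours outside $\Lambda'$ are covered by Lemma~\ref{lem:product}.
\end{proof}

\begin{lemma}\label{lem:inter}
There is a function $\chi$ on sets of points such that $r(x,y)=\chi(x\cap y)$ for all $x,y\in X$.
\end{lemma}
\begin{proof}
Put $\sigma=x\cap y$. One at a time, replace each point of $x\setminus\sigma$, and then each point of $y\setminus\sigma$, by an independent uniformly random point of the same part. By Lemma~\ref{lem:twin} and its transpose, at each step, with probability $1-\eps$, the new point lies in neither of the two current vertices and the relation between them is unchanged. There are at most $2K$ steps. So, with probability greater than $1/2$, the final two sets are vertices in the relation $R_{r(x,y)}$. Their joint distribution depends only on $\sigma$. Hence $r(x,y)$ depends only on $\sigma$.
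\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
By Lemma~\ref{lem:product}, $X$ is the vertex set of $J(m,k)^{\otimes\ell}$, and $m\geq3k$.

Let $\tau,\tau_1$ be sets of points with $|\tau\cap P|=|\tau_1\cap P|\leq k$ for every part $P$. We show that $\chi(\tau)=\chi(\tau_1)$. Choose $\sigma$ disjoint from $\tau\cup\tau_1$ such that $x=\sigma\cup\tau$ and $x_1=\sigma\cup\tau_1$ are vertices. Choose vertices $y,y_1,z$ with
\[
 x\cap y=x_1\cap y_1=\sigma,\qquad x\cap z=\tau,\qquad z\cap y=\varnothing .
\]
By Lemma~\ref{lem:inter}, we have $r(x,y)=r(x_1,y_1)$. Hence there is a vertex $z_1$ with $r(x_1,z_1)=r(x,z)$ and $r(z_1,y_1)=r(z,y)$. Since intersection sizes are coherent, $|x_1\cap z_1|=|\tau_1|$ and $z_1\cap y_1=\varnothing$. This forces $x_1\cap z_1=\tau_1$, so
\[
 \chi(\tau_1)=r(x_1,z_1)=r(x,z)=\chi(\tau).
\]
Therefore every relation of $\X$ is a union of relations of $J(m,k)^{\otimes\ell}$.

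It remains to show that $r(x,y)$ determines the multiset of entries of $s(x,y)=(s_1,\ldots,s_\ell)$. The graph $\Lambda$ is the Cartesian product of $\ell$ Johnson graphs. The number of vertices at distance $u$ from $x$ that lie on a geodesic from $x$ to $y$ is coherent. It is the coefficient of $T^u$ in $\prod_{j}L_{s_j}(T)$, where
\[
 L_s(T)=\sum_{u=0}^s\binom su^2T^u=(1-T)^s\,\mathsf P_s\Bigl(\frac{1+T}{1-T}\Bigr)
\]
and $\mathsf P_s$ is the Legendre polynomial. The zeros of consecutive Legendre polynomials lie in $(-1,1)$ and interlace strictly. So the zeros of $L_s$ are real, and the largest one increases strictly with $s\geq1$. The largest zero of the product thus determines $\max_js_j$. Dividing by the corresponding factor and repeating, we recover the multiset. Hence $\X$ is a Cameron sandwich.
\end{proof}

\section{Diameters of displacement graphs}\label{sec:diam}

In this section, we show that an automorphism with small support has displacement graphs of small diameter. We then deduce Theorem~\ref{thm:main}.

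Let $\Gamma$ be a displacement graph of an automorphism of a primitive scheme which moves $\mu n$ vertices. Let $\mathsf B_t(z)$ be the ball of radius $t$ about $z$ in $\Gamma$, and let $v(t)$ be its size. Let $\rho\geq1$ be the least integer with $v(\rho)>n/2$. Then $\Gamma$ has diameter at most $2\rho$.

Suppose that $f$ is coherent and that $|f(z,x)-f(z,x')|\leq1$ for all $z$ and all edges $xx'$ of $\Gamma$. Lemma~\ref{lem:dist} gives $\sum_z|f(z,x)-f(z,x')|\leq\mu n$ on each edge. Summing along paths, we obtain
\begin{equation}\label{eq:conc}
 \frac1{n^3}\sum_{z,x,y\in X}|f(z,x)-f(z,y)|\leq2\mu\rho .
\end{equation}
Both lemmas below find such a function $f$ whose values are widely spread when $\rho$ is large.

\begin{lemma}\label{lem:general}
Put $s=\lceil\sqrt{\log n}\,\rceil$. Then $\rho<4^s$ or $\mu\geq2^{-3s-3}$.
\end{lemma}
\begin{proof}
Assume $\rho\geq4^s$, and put $t_0=\lfloor\rho/4^s\rfloor$. The product of the ratios $v(4t)/v(t)$ over $t=t_0,4t_0,\ldots,4^{s-1}t_0$ is at most $n$. So one of these values of $t$ has $v(4t)\leq2^sv(t)$. It also satisfies $2^{-2s-1}\rho\leq t\leq\rho/4$.

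Fix $z$, and take a maximal family of disjoint balls of radius $t$ with centres in $\mathsf B_{\rho-2t}(z)$. It has at most $v(\rho-t)/v(t)$ members. The balls of radius $4t$ with the same centres cover $\mathsf B_\rho(z)$. Hence $v(\rho-t)\geq2^{-s}v(\rho)>2^{-s-1}n$.

At least $n/2$ vertices have distance at least $\rho$ from $z$. Taking $f$ to be the distance in \eqref{eq:conc}, we get $t\,v(\rho-t)/n\leq2\mu\rho$. The bound on $\mu$ follows.
\end{proof}

\begin{lemma}\label{lem:comm}
Suppose that $\X$ is commutative, and put $L=\lceil2\log n\rceil$. Then $\rho<L$ or $\mu\geq1/(24L)$.
\end{lemma}
\begin{proof}
Assume $\rho\geq L$, and put $w=\lfloor\rho/L\rfloor\geq\rho/(2L)$. Since $(3/2)^L>n$, some $t\in\{0,w,\ldots,(L-1)w\}$ satisfies $v(t+w)\leq\frac32v(t)$. As $t<\rho$, we have $v(t)\leq n/2$.

For $Y\subseteq X$, let $Y^+$ be the set of vertices within distance $w$ of $Y$. Let $\kappa\leq3/2$ be the minimum of $|Y^+|/|Y|$ over all nonempty subsets $Y$ of all balls of radius $t$. Suppose that it is attained by $Y\subseteq\mathsf B_t(z)$.

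We first replace $Y$ by a union of cells $R_i(z)$. Let $h$ and $h^+$ be the functions obtained by averaging $\one_Y$ and $\one_{Y^+}$ over each cell. Between any two cells, the relation ``distance at most $w$'' is biregular. Hence $h^+(x')\geq h(x)$ whenever $x,x'$ have distance at most $w$. It follows that
\[
 \int_0^1|\{h>u\}^+|\,du\leq\int_0^1|\{h^+>u\}|\,du=|Y^+|=\kappa\int_0^1|\{h>u\}|\,du .
\]
So some nonempty level set $\{h>u\}\subseteq\mathsf B_t(z)$ also attains the minimum. It has the form $U(z)$ for a coherent relation $U$. By coherence, $U(y)\subseteq\mathsf B_t(y)$ and $|U(y)^+|=\kappa|U(y)|$ for every vertex $y$.

As in \cite{Petridis}, every union $V$ of sets $U(y)$ satisfies $|V^+|\leq\kappa|V|$. This follows by induction, since the minimality of $\kappa$ gives
\[
 |(V\cup U(y))^+|\leq|V^+|+|U(y)^+|-|(V\cap U(y))^+|\leq\kappa|V\cup U(y)| .
\]

Let $f(z,x)$ be the distance from $x$ to $U(z)$, and put $V_j=\{x\mid f(z,x)\leq j\}$. The function $f$ is coherent. Since $U$ commutes with $\Gamma$, we have $V_j=\bigcup_{y\in\mathsf B_j(z)}U(y)$. Therefore $|V_{j+w}|\leq\frac32|V_j|$ for all $j\geq0$. Now $|V_0|\leq n/2$, so there is a largest $j$ with $|V_j|\leq n/2$. For this $j$, we get $|V_j|>n/3$ and $|V_{j+w}|\leq3n/4$. The left-hand side of \eqref{eq:conc} is thus at least $2\cdot\frac13\cdot\frac14\,w$. Hence $\mu\geq w/(12\rho)\geq1/(24L)$.
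\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\X$ is not a Cameron sandwich, $d\geq2$ and $n\geq3$. By Theorem~\ref{thm:diam}, we have $\mu>D^{-C_0}$ whenever $D\geq2$ bounds the diameters of the displacement graphs. Taking $D=d$ gives (ii). By Lemma~\ref{lem:general}, either $\mu\geq2^{-3s-3}$ or we may take $D=2^{2s+1}$, which gives (i). By Lemma~\ref{lem:comm}, in the commutative case either $\mu\geq1/(24L)$ or we may take $D=2L$, which gives (iii).
\end{proof}

\begin{corollary}\label{cor:groups}
There is an absolute constant $C$ with the following property. Let $G$ be a primitive permutation group of degree $n$ which is not $2$-transitive. Suppose that a non-identity element of $G$ moves fewer than $n\,2^{-C\sqrt{\log n}}$ points. Then $G$ is a subgroup of $S_m\wr S_\ell$ acting on $\ell$-tuples of $k$-subsets of an $m$-set, where $k\ell\geq2$, and its orbitals form a Cameron sandwich.
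\end{corollary}
\begin{proof}
The orbitals of $G$ form a primitive scheme with $d\geq2$. By Lemma~\ref{lem:general}, the assumptions of Theorem~\ref{thm:diam} hold when $C$ is large. The group $G$ permutes $\Q$ and its parts, so Lemma~\ref{lem:product} gives the embedding.
\end{proof}

\begin{remark}
With the classification of finite simple groups, the threshold in Corollary~\ref{cor:groups} can be taken to be $n/3$ by \cite{LS}. The point of the corollary is its elementary proof.
\end{remark}

\section{Concluding remarks}

We have shown that one automorphism with small support places a primitive association scheme between the multivariate $P$- and $Q$-polynomial schemes $J(m,k)^{\otimes\ell}$ and $\mathcal C(m,k,\ell)$. This proves the bounded-rank form of Babai's motion conjecture, with Cameron sandwiches as the exceptions and with polynomial dependence on the rank. For unbounded rank, it proves the conjecture up to a factor $2^{O(\sqrt{\log n})}$, and up to a polylogarithmic factor for commutative schemes.

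We have not proved the conjecture with an absolute constant $\gamma$. Our argument starts from a relation containing almost all pairs. The scheme $J(m,k)$ with $k$ a small fixed multiple of $m$ has no such relation, although a transposition moves only a small proportion of its vertices. Recognizing schemes in this range seems to need a further idea. A more immediate question is whether Lemma~\ref{lem:comm} holds without commutativity. By Theorem~\ref{thm:diam}, this would give the polylogarithmic bound for all primitive schemes.

\begin{thebibliography}{99}

\bibitem{Babai81}
L.~Babai, On the order of uniprimitive permutation groups, \emph{Ann. of Math.} \textbf{113} (1981), 553--568.

\bibitem{Babai14}
L.~Babai, On the automorphism groups of strongly regular graphs I, in: \emph{Proceedings of the 5th Conference on Innovations in Theoretical Computer Science}, ACM, 2014, 359--368.

\bibitem{BI}
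E.~Bannai and T.~Ito, \emph{Algebraic Combinatorics I: Association Schemes}, Benjamin/Cummings, 1984.

\bibitem{BKZZ}
E.~Bannai, H.~Kurihara, D.~Zhao and Y.~Zhu, Multivariate $P$- and/or $Q$-polynomial association schemes, \emph{J. Combin. Theory Ser. A} (2025); arXiv:2305.00707.

\bibitem{BCPVZ}
P.-A.~Bernard, N.~Cramp\'e, L.~Poulain d'Andecy, L.~Vinet and M.~Zaimi, Bivariate $P$-polynomial association schemes, \emph{Algebr. Comb.} \textbf{7} (2024), 361--382.

\bibitem{Cameron}
P.~J.~Cameron, Finite permutation groups and finite simple groups, \emph{Bull. London Math. Soc.} \textbf{13} (1981), 1--22.

\bibitem{Eberhard}
S.~Eberhard, Hamming sandwiches, \emph{Combinatorica} \textbf{43} (2023), 277--298.

\bibitem{KivvaDRG}
B.~Kivva, A characterization of Johnson and Hamming graphs and proof of Babai's conjecture, \emph{J. Combin. Theory Ser. B} \textbf{151} (2021), 339--374.

\bibitem{Kivva4}
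B.~Kivva, On the automorphism groups of rank-4 primitive coherent configurations, preprint, 2021.

\bibitem{KivvaThesis}
B.~Kivva, \emph{Coherent Configurations: Motion, Spectral Properties, Robustness}, Ph.D. thesis, University of Chicago, 2022.

\bibitem{LS}
M.~W.~Liebeck and J.~Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces, \emph{Proc. London Math. Soc.} \textbf{63} (1991), 266--314.

\bibitem{Petridis}
G.~Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, \emph{Combinatorica} \textbf{32} (2012), 721--733.

\bibitem{PS}
L.~Pyber and S.~V.~Skresanov, On the automorphism group of a distance-regular graph, arXiv:2312.00383.

\bibitem{SW}
X.~Sun and J.~Wilmes, Faster canonical forms for primitive coherent configurations, in: \emph{Proceedings of the 47th ACM Symposium on Theory of Computing}, ACM, 2015, 693--702.

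\bibitem{Zhu}
Y.~Zhu, Trivariate $P$- and $Q$-polynomial structures for interior shells of the Grassmann scheme, arXiv:2610.19974.

\end{thebibliography}

\end{document}
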